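\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Rad}{Rad}

\begin{document}

\title[A Sharp Black Hole Existence Theorem]
{Scalar Curvature Deformations of Initial Data and a Sharp Version of the Schoen-Yau Black Hole Existence Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The black hole existence theorem of Schoen-Yau, as extended by Hirsch-Kazaras-Khuri-Zhang to dimensions $n\leq 7$, produces an apparent horizon when $\mu-|J|\geq\Lambda$ on a region of radius at least $\pi\sqrt{2n/((n+1)\Lambda)}$. We lower this threshold to $\pi\sqrt{2(n-1)/(n\Lambda)}$. When size is measured with cubes, the new criterion holds in every dimension $n\geq3$ and its constant is optimal. The proof rests on a deformation theorem. A compact initial data set $(M^n,g,k)$ with untrapped boundary and no apparent horizon carries, for each $\varepsilon>0$, a metric $\tilde g\geq g$ whose scalar curvature is pointwise at least $2(\mu-|J|)-\varepsilon$. Thus Riemannian width inequalities pass to horizon-free initial data with no loss in the constant.
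\end{abstract}

\maketitle

\section{Introduction}

In \cite{SY}, Schoen-Yau proved that matter which is dense throughout a large enough region must be accompanied by a black hole. The setting is that of an initial data set $(M^n,g,k)$, consisting of a Riemannian manifold and a symmetric 2-tensor, with energy and momentum densities
\begin{equation}
\mu=\tfrac12\left(R+(\Tr k)^2-|k|^2\right),\qquad J=\Div\left(k-(\Tr k)g\right).
\end{equation}
Throughout, $M^n$ is smooth, connected, and oriented. A hypersurface $\Sigma$ with a chosen unit normal has null expansions $\theta_\pm=H\pm\Tr_\Sigma k$, and $\partial M^n$ is called \textit{untrapped} if it is nonempty and $\theta_\pm>0$ for the outer normal. By an \textit{apparent horizon} we mean a nonempty compact almost minimizing boundary in the interior $\mathring M^n$, in the sense of \cite{Eichmair}, on which $\theta_+\equiv0$ or $\theta_-\equiv 0$. This is a closed smooth embedded hypersurface if $n\leq7$. In higher dimensions it is smooth away from a closed set of Hausdorff dimension at most $n-8$.

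Suppose that $M^n$ is compact with untrapped boundary, and that $\mu-|J|\geq\Lambda>0$ on a region $\Omega$. Schoen-Yau showed for $n=3$, and Hirsch-Kazaras-Khuri-Zhang \cite[Theorem 1.5]{HKKZ} for $3\leq n\leq7$, that an apparent horizon is present whenever
\begin{equation}\label{old}
\Rad(\Omega)\geq\pi\sqrt{\frac{2n}{(n+1)\Lambda}}.
\end{equation}
Two notions of radius are allowed in \cite{HKKZ}. A Riemannian cube $[-1,1]^n$ whose pairs of opposite faces are at distances $\ell_1,\ldots,\ell_n$ has \textit{cubical-width} $(\sum_i\ell_i^{-2})^{-1/2}$. The \textit{cubical-radius} $\Rad_c(\Omega)$ is the supremum of this quantity over cubes isometrically immersed in $\Omega$. A \textit{nonPSC-band} is a compact oriented Riemannian $n$-manifold whose boundary is divided into two nonempty unions of components, which cannot be separated by an embedded hypersurface admitting positive scalar curvature. Its width is the distance between the two parts. The \textit{torical-radius} $\Rad_t(\Omega)$ is the supremum of widths of nonPSC-bands isometrically immersed in $\Omega$.

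The constant in \eqref{old} is larger than the one known from Riemannian geometry. If $R\geq2\Lambda>0$, then
\begin{equation}\label{riem}
\mathrm{width}\leq\pi\sqrt{\frac{2(n-1)}{n\Lambda}}
\end{equation}
holds for the cubical-width of a cube in any dimension, by Gromov \cite[Section 3.8]{Gromov2} and Wang-Xie-Yu \cite[Theorem 1.1]{WXY}. It also holds for nonPSC-bands with $n\leq7$, by Gromov \cite{Gromov1,Gromov2} and R\"ade \cite{Rade}. The discrepancy has a clear source. Jang's equation does not produce a metric with $R\geq2\Lambda$, but only one with $-\Delta+\frac12R\geq\Lambda$, and in width estimates this spectral bound costs exactly one dimension. The spectral band inequalities of \cite{HKKZ} are sharp, as is shown by the rigidity statements there and in Chai-Sun \cite{ChaiSun}, so the loss cannot be recovered at that stage. Our main result is that it can be avoided altogether.

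\begin{theorem}\label{main}
Let $n\geq3$, and let $(M^n,g,k)$ be a compact initial data set with untrapped boundary. Assume that $\mu-|J|\geq\Lambda>0$ on a compact region $\Omega\subset M^n$, and that
\begin{equation}\label{new}
\Rad(\Omega)>\pi\sqrt{\frac{2(n-1)}{n\Lambda}},
\end{equation}
where either $\Rad=\Rad_c$, or $n\leq7$ and $\Rad=\Rad_t$. Then $M^n$ contains an apparent horizon. For the cubical-radius, and in each dimension $n\geq 3$, the statement is false if the right-hand side of \eqref{new} is replaced by any smaller number.
\end{theorem}

Compared with \eqref{old}, the density required of a region of given size drops by the factor $1-n^{-2}$. In dimension 3 the original Schoen-Yau threshold $\pi\sqrt{3/(2\Lambda)}$ becomes $\pi\sqrt{4/(3\Lambda)}$; see Section \ref{comparison}. Two questions are left open: we do not treat equality in \eqref{new}, and we do not know whether the constant is also optimal for the torical-radius.

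Theorem \ref{main} follows from \eqref{riem} and the next result, which involves no energy condition and no notion of size.

\begin{theorem}\label{deform}
Let $n\geq3$, and let $(M^n,g,k)$ be a compact initial data set with untrapped boundary which contains no apparent horizon. Then for each $\varepsilon>0$ there is a smooth Riemannian metric $\tilde g$ on $M^n$ with
\begin{equation}
\tilde g\geq g,\qquad R_{\tilde g}\geq2(\mu-|J|)-\varepsilon,
\end{equation}
where $\mu$ and $|J|$ are those of the original data.
\end{theorem}

The metric is built from a warped Jang graph $g+\phi^2df^2$. Such graphs were introduced by Bray-Khuri \cite{BrayKhuri}, who proposed choosing $\phi$ so as to cancel the divergence term in the scalar curvature. The closest antecedent of our method is the recent work of OpenAI \cite{OA1,OA2} on the spacetime Penrose inequality, where graph and conformal deformations are combined to produce metrics of nonnegative scalar curvature. The general design of the system used here should be credited to that line of work. This includes tying the conformal factor to the warping factor, adapting the trace equation to a combined unknown, and bounding the conformal factor from below by a penalty. No result of \cite{OA1,OA2} is used. The capillarity term comes from Schoen-Yau \cite{SY2}, and as in Brendle-Wang \cite{BW} it is kept small rather than removed.

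The particular difficulty here is that a \textit{positive} lower bound for scalar curvature is destroyed by a large conformal factor. We therefore take this factor to be a very small power $\phi^{2\gamma/(n-1)}$ of the warping, and prove estimates which are polynomial in $\gamma^{-1}$. The conformal factor is then close to 1 outside a set whose volume decays faster than any power of $\gamma$, and a linear equation repairs the curvature on that set.

In the asymptotically flat setting, Theorem \ref{main} gives the optimal form of \cite[Corollary 1.6]{HKKZ}.

\begin{corollary}\label{cor}
Let $(M^n,g,k)$, $n\geq3$, be a complete asymptotically flat initial data set without boundary, containing a cube on which
\begin{equation}
\mu-|J|>\frac{2(n-1)\pi^2}{n}\sum_{i=1}^n\frac1{\ell_i^2}.
\end{equation}
Then there is an apparent horizon in $M^n$. The constant cannot be decreased.
\end{corollary}

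The paper is arranged as follows. Section \ref{sec2} introduces the elliptic system and computes the scalar curvature of the associated metric, and Section \ref{sec3} contains the a priori estimates. Theorem \ref{deform} is proved in Section \ref{sec4}. Theorem \ref{main} and Corollary \ref{cor}, including the examples which show optimality, occupy Section \ref{sec5}. Higher regularity and the degree argument are placed in an appendix.

\section{The Warped Jang Graph Approach}\label{sec2}

In this section we set up a coupled system for the height $f$ and the warping factor $\phi$. It is posed on a closed manifold, so that no boundary estimates are needed.

\subsection{Background}
Let $(M^n,g,k)$ be compact with untrapped boundary. Extend the data smoothly to an exterior collar $\partial M^n\times[0,3r_0]$ on which $g=dr^2+g_r$, with $r_0$ so small that $\theta_\pm>0$ on each level set of $r$. Multiply $k$ by a cut-off function of $r$ which takes values in $[0,1]$, equals 1 near $r=0$, and vanishes for $r\geq r_0$. Then replace $g_r$ by $g_{\chi(r)}$, where $\chi:[0,3r_0]\to[0,3r_0]$ is smooth, nondecreasing, equal to the identity on $[0,r_0]$, and constant near $3r_0$. On the enlarged manifold $M'$ we have
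\begin{equation}\label{collar}
\theta_\pm\geq0\quad\text{on every level set of }r,
\end{equation}
while near $\partial M'$ the metric is a product and $k=0$. Let $D$ be the double of $M'$, with reflection $\iota$, and extend the data smoothly by $\iota^*g=g$ and $\iota^*k=-k$. Unless indicated otherwise, all operations refer to $g$, which is used to identify vectors with 1-forms and 2-tensors with endomorphisms.

For a symmetric 2-tensor $B$ write
\[
\Pi(B)=B-(\Tr B)g,\qquad \mu_B=\tfrac12\left(R-\langle\Pi(B),B\rangle\right),\qquad J_B=\Div\Pi(B).
\]
Given $f,\lambda\in C^\infty(D)$, set $\phi=e^\lambda$ and
\begin{equation}
W=\sqrt{1+\phi^2|\nabla f|^2},\quad w=\frac{\phi\nabla f}{W},\quad s=|w|^2=1-W^{-2},\quad N=\phi W,\quad K=\frac{\phi\nabla^2f}{W}.
\end{equation}
The metric $\bar g=g+\phi^2df^2$ has inverse $\mathrm{Id}-w\otimes w$ and volume form $W\,dV$. Pointwise computations will be made in an orthonormal frame with $w=|w|e_1$. Greek indices run from $2$ to $n$, and $B^\perp$ denotes the block $(B_{\alpha\beta})$. Since $\nabla_i(\phi f_j)=W(K_{ij}+\lambda_iw_j)$, we have
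\begin{equation}\label{dw}
\nabla\log W=K(w)+s\nabla\lambda,\qquad \nabla_iw_\alpha=K_{i\alpha},\qquad \nabla_iw_1=(1-s)(K_{i1}+|w|\lambda_i).
\end{equation}
The first formula in the next lemma is a version of the generalized Schoen-Yau identity of \cite{BrayKhuri}.

\begin{lemma}\label{identity}
Let $h=K+d\lambda\otimes w+w\otimes d\lambda$. If $\kappa$ is any smooth symmetric 2-tensor and $B=h-\kappa$, then
\begin{equation}\label{SYid}
\tfrac12R_{\bar g}=\mu_\kappa-J_\kappa(w)+\tfrac12\langle\Pi(B),B\rangle-N^{-1}\Div\left(N\Pi(B)w\right).
\end{equation}
Moreover, at a critical point of $\lambda$, and with $S=\Tr K^\perp$,
\begin{equation}\label{gauss}
\tfrac12R_{\bar g}=\tfrac12R-\Ric(w,w)+\tfrac12\left(S^2-|K^\perp|^2\right)+(1-s)\Big(SK_{11}-\sum_\alpha K_{1\alpha}^2\Big)-s\sum_\alpha\nabla_{\alpha\alpha}\lambda.
\end{equation}
\end{lemma}

\begin{proof}
In the static spacetime $(D\times\mathbb R,\mathbf g=\bar g-\phi^2d\tau^2)$, the graph $\tau=f$ has induced metric $g$. Along it $\partial_\tau=N(\mathbf n-w)$, where $\mathbf n$ is the future unit normal. By Killing's equation, its second fundamental form is the symmetric part of $N^{-1}\nabla(Nw)$, which is $h$. The level sets of $\tau$ are totally geodesic, so the Einstein tensor satisfies $\mathbf G(\partial_\tau,\cdot)=-\frac12R_{\bar g}\,\mathbf g(\partial_\tau,\cdot)$. Evaluating on $\mathbf n$ and using the Gauss-Codazzi equations of the graph gives
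\begin{equation}\label{static}
\tfrac12R_{\bar g}=\mu_h-J_h(w).
\end{equation}
Formula \eqref{SYid} now follows from
\begin{align*}
\mu_h-\mu_\kappa&=-\langle\Pi(B),h\rangle+\tfrac12\langle\Pi(B),B\rangle,\\
J_h(w)-J_\kappa(w)&=-\langle\Pi(B),h\rangle+N^{-1}\Div\left(N\Pi(B)w\right).
\end{align*}
At a critical point of $\lambda$ we have $h=K$ and $\nabla\log(\phi/W)=-K(w)$. Since $\Div\Pi(\nabla^2f)=\Ric(\nabla f)$, at such a point
\[
J_h(w)=\Ric(w,w)-\langle\Pi(K)w,K(w)\rangle+s\sum_\alpha\nabla_{\alpha\alpha}\lambda.
\]
Here $\langle\Pi(K)w,K(w)\rangle=s(\sum_\alpha K_{1\alpha}^2-SK_{11})$, and substitution into \eqref{static} yields \eqref{gauss}.
\end{proof}

\subsection{The coupled system}
Fix $\varepsilon\in(0,1)$, and let $\gamma\in(0,\frac12]$ be a parameter. Consider the symmetric endomorphism
\begin{equation}\label{A}
A=\mathrm{Id}-\frac{1+\gamma}{\gamma+s}\,w\otimes w.
\end{equation}
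It is the identity on $e_1^\perp$, and its eigenvalue in the direction $e_1$ is
\begin{equation}\label{a}
a=\frac{\gamma(1-s)}{\gamma+s},\qquad \frac\gamma2W^{-2}\leq a\leq W^{-2}.
\end{equation}
Write $|X|_A^2=\langle AX,X\rangle$, and define
\begin{equation}
\begin{gathered}
Z=\log W+\gamma\lambda,\qquad \kappa=k+\gamma fg,\qquad E=K-\kappa,\\
V=A\left(\nabla Z-\kappa(w)\right),\qquad \mathcal E^2=\Tr(AE^2)+|\nabla\lambda|_A^2.
\end{gathered}
\end{equation}
The system to be solved on $D$ is
\begin{align}
\Tr(AE)&=0,\label{I}\\
N^{-1}\Div(NV)&=\varepsilon+\gamma\sqrt{1+\mathcal E^2}+\frac{\gamma sW}{\phi}-\frac1{\gamma^2\phi}.\label{II}
\end{align}
The first equation replaces Jang's equation. In the second, the last term on the right will bound $\phi$ from below, and the other three will bound $Z$ from above. To a solution we associate the metric
\begin{equation}
\hat g=e^{2t}\bar g,\qquad t=\frac{\gamma\lambda}{n-1}.
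\end{equation}

\begin{proposition}\label{curvature}
Every smooth solution of \eqref{I}, \eqref{II} satisfies
\begin{equation}\label{Rhat}
\tfrac12e^{2t}R_{\hat g}\geq\mu-|J|-\varepsilon-7\gamma-(n-1)\gamma|f||\Tr k|+\frac1{\gamma^2\phi}.
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{identity} with $B=E+d\lambda\otimes w+w\otimes d\lambda$. Equation \eqref{I} says that $\Tr E=\frac{1+\gamma}{\gamma+s}E(w,w)$, and hence $\Pi(E)w=AE(w)$. Also
\[
(\gamma+s)A=(s\,\mathrm{Id}-w\otimes w)+\gamma(\mathrm{Id}-w\otimes w).
\]
If $\bar\nabla$ is the gradient of $\bar g$, it follows with the help of \eqref{dw} that
\[
\Pi(B)w+\gamma\bar\nabla\lambda=A\left(E(w)+(\gamma+s)\nabla\lambda\right)=V.
\]
Let $b=\frac{n-2}{2(n-1)}<\frac12$. We have
\[
N^{-1}\Div(N\bar\nabla\lambda)=\Delta_{\bar g}\lambda+|d\lambda|^2_{\bar g},\qquad
\tfrac12e^{2t}R_{\hat g}=\tfrac12R_{\bar g}-\gamma\Delta_{\bar g}\lambda-b\gamma^2|d\lambda|_{\bar g}^2,
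\]
and so \eqref{SYid} becomes
\begin{equation}\label{key}
\tfrac12e^{2t}R_{\hat g}=\mu_\kappa-J_\kappa(w)+Q-N^{-1}\Div(NV),
\end{equation}
with $Q=\frac12\langle\Pi(B),B\rangle+\gamma(1-b\gamma)|d\lambda|^2_{\bar g}$.

To estimate $Q$, let $\mathring E^\perp$ be the trace-free part of $E^\perp$. Using $\Tr E^\perp=-aE_{11}$ and $\gamma(1-s)=a(\gamma+s)$, we find
\begin{equation}
\begin{split}
Q={}&\tfrac12|\mathring E^\perp|^2+\sum_\alpha\left[(E_{1\alpha}+|w|\lambda_\alpha)^2+\gamma(1-b\gamma)\lambda_\alpha^2\right]\\
&+a\left[(1-ba)E_{11}^2+2|w|E_{11}\lambda_1+(1-b\gamma)(\gamma+s)\lambda_1^2\right].
\end{split}
\end{equation}
Each bracket is a quadratic form in two variables whose trace lies in $(0,3]$. Their determinants are $\gamma(1-b\gamma)$ and
\[
(1-ba)(1-b\gamma)(\gamma+s)-s=\gamma\left[1-b-b\gamma(1-b+bs)\right],
\]
and both are at least $\gamma/4$. Thus their eigenvalues are at least $\gamma/12$. On the other hand,
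\[
\mathcal E^2\leq|\mathring E^\perp|^2+2\sum_\alpha(E_{1\alpha}^2+\lambda_\alpha^2)+2a(E_{11}^2+\lambda_1^2).
\]
Therefore $Q\geq\frac\gamma{24}\mathcal E^2\geq\gamma\sqrt{1+\mathcal E^2}-7\gamma$. Finally, since $\langle\nabla f,w\rangle=sW/\phi$,
\[
\mu_\kappa-J_\kappa(w)=\mu-J(w)+(n-1)\gamma f\Tr k+\frac{n(n-1)}2\gamma^2f^2+(n-1)\frac{\gamma sW}\phi.
\]
Inserting these facts and \eqref{II} into \eqref{key} gives \eqref{Rhat}.
\end{proof}

The main analytic result is the following. It does not require the absence of horizons.

\begin{theorem}\label{existence}
There are constants $\gamma_0,C>0$, depending only on $(D,g,k)$ and $\varepsilon$, such that for each $\gamma\in(0,\gamma_0]$ the system \eqref{I}, \eqref{II} has a smooth solution with $f\circ\iota=-f$ and $\lambda\circ\iota=\lambda$, which satisfies
\begin{equation}\label{bounds}
\gamma|f|\leq C,\qquad\phi\geq1,\qquad e^Z\leq\gamma^{-C},\qquad\int_D\phi\,dV\leq\gamma^{-C}.
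\end{equation}
\end{theorem}

\section{The A Priori Estimates}\label{sec3}

Here we show that every smooth solution satisfies \eqref{bounds} when $\gamma$ is small; existence is then deduced in Appendix \ref{app}. The letter $C$ stands for constants depending only on $(D,g)$, $\varepsilon$, and a $C^1$ bound for $k$. In particular, the estimates are uniform when $k$ is replaced by $\varsigma k$ with $\varsigma\in[0,1]$. The letter $P$ stands for positive constants which are at most $\gamma^{-C}$. Both may change from line to line.

\subsection{The lower bound}

\begin{lemma}\label{floor}
We have $\gamma|f|\leq C$, and $\phi\geq1$ if $\gamma$ is sufficiently small.
\end{lemma}

\begin{proof}
At a critical point of $f$, equation \eqref{I} reads $\phi\Delta f=\Tr k+n\gamma f$. Evaluating at the extrema of $f$ gives $n\gamma|f|\leq\max|\Tr k|$. Hence $|\kappa|\leq C$.

Now consider a minimum point of $\lambda$. There $e^{2t}R_{\hat g}\leq R_{\bar g}$, and the last term of \eqref{gauss} is nonpositive. Equation \eqref{I} states that $S+aK_{11}=y$, where $y=\Tr(A\kappa)$ is bounded by $C$. With $\rho=(1-s)/a=1+s/\gamma\in[1,2/\gamma]$ we obtain
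\[
\tfrac12S^2+(1-s)SK_{11}=\tfrac12S^2+\rho S(y-S)\leq\rho\left(yS-\tfrac12S^2\right)\leq\frac{y^2}\gamma.
\]
Thus $e^{2t}R_{\hat g}\leq C/\gamma$ at this point. Comparison with \eqref{Rhat} shows that $\gamma^{-2}\phi^{-1}\leq C/\gamma$ there, so that $\min\phi\geq(C\gamma)^{-1}$.
\end{proof}

From now on $\gamma$ is taken small enough for Lemma \ref{floor} to apply. In particular $\lambda\geq0$ and $Z\geq0$.

\subsection{The upper bound}
The tensor $A$ degenerates as $W\to\infty$, and so in the iteration below the usual Sobolev inequality is replaced with an inequality of Serre \cite[Theorem 2.3]{Serre}. It states that a smooth compactly supported field $T$ of positive semidefinite symmetric matrices on $\mathbb R^n$ satisfies $\|(\det T)^{1/n}\|_{L^{n/(n-1)}}\leq c(n)\|\Div T\|_{L^1}$. Applying this in coordinate charts to $\chi_iT$, for a partition of unity $\{\chi_i\}$, gives
\begin{equation}\label{serre}
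\big\|(\det T)^{1/n}\big\|_{L^{n/(n-1)}(D)}\leq C\int_D\left(|\Div T|+|T|\right)dV
\end{equation}
for smooth positive semidefinite symmetric tensors on $D$.

\begin{lemma}\label{divA}
We have $|\Div(NA)|\leq PN(1+\mathcal E)$.
\end{lemma}

\begin{proof}
Let $\omega=\frac{1+\gamma}{\gamma+s}$, and note that $\omega$ and its derivative $\omega'$ with respect to $s$ are bounded by $P$. By \eqref{A} and \eqref{dw},
\[
N^{-1}\Div(NA)=A\left(K(w)+(1+s)\nabla\lambda\right)-\omega(\Div w)w-\omega\nabla_ww-2\omega's\,(\nabla_1w_1)\,w.
\]
According to \eqref{dw}, the components $K_{11}$ and $\lambda_1$ occur on the right only with a factor of $a$ or of $1-s\leq2a/\gamma$. Hence the right-hand side is bounded in norm by
\[
P\Big(|K^\perp|+\sum_\alpha\left(|K_{1\alpha}|+|\lambda_\alpha|\right)+a|K_{11}|+a|\lambda_1|\Big).
\]
This is at most $P(1+\mathcal E)$, because $a\leq\sqrt a$ and $|K-E|\leq C$.
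\end{proof}

\begin{proposition}\label{ceiling}
We have $\int_D\phi\,dV\leq P$ and $e^Z\leq P$.
\end{proposition}

\begin{proof}
For $m>0$ let $u=Ne^{mZ}$ and $I(m)=\int_Du\,dV$. Choose a constant $\kappa_0\geq1$, independent of $\gamma$, with $|\kappa|\leq\kappa_0$. Then $\langle V,\nabla Z\rangle\geq\frac12|\nabla Z|_A^2-\frac12\kappa_0^2$. Multiplying \eqref{II} by $u$ and integrating by parts produces
\begin{equation}\label{energy}
\int_Du\left(\frac m2|\nabla Z|_A^2+\varepsilon+\gamma\mathcal E+\frac{\gamma sW}\phi\right)dV\leq\int_Du\left(\frac m2\kappa_0^2+\frac1{\gamma^2\phi}\right)dV.
\end{equation}
First take $m=m_0:=\varepsilon/\kappa_0^2$, so that
\[
\int_Du\left(\frac\varepsilon2+\frac{\gamma sW-\gamma^{-2}}\phi\right)dV\leq0.
\]
The expression in parentheses is at least $\varepsilon/4$, except where both $\phi\leq4\varepsilon^{-1}\gamma^{-2}$ and $sW\leq\gamma^{-3}$. On the exceptional set it is at least $-\gamma^{-2}$, and there $u\leq P$ since $W\leq1+sW$. It follows that $I(m_0)\leq P$. As $\phi\leq u$, the first assertion is proved.

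Next let $m\geq m_0$. From \eqref{energy} and $\phi\geq1$ we obtain
\begin{equation}\label{energy2}
\int_Du\left(m|\nabla Z|_A^2+\mathcal E+\frac W\phi\right)dV\leq PmI(m).
\end{equation}
Observe that $\Div(uA)=e^{mZ}\Div(NA)+muA\nabla Z$, and that $|A\nabla Z|\leq1+|\nabla Z|_A^2$. Thus Lemma \ref{divA} and \eqref{energy2} give $\int_D|\Div(uA)|\,dV\leq PmI(m)$. Since $\det A=a$, inequality \eqref{serre} with $T=uA$ yields
\begin{equation}\label{gain}
\|ua^{1/n}\|_{L^{n/(n-1)}}\leq PmI(m).
\end{equation}
By \eqref{a} we have $auW/\phi=aW^2e^{mZ}\geq\frac\gamma2e^{mZ}$. Therefore, with $q=1+\frac1n$, H\"older's inequality implies
\[
\left(\frac\gamma2\right)^{1/n}I(qm)\leq\int_Dua^{1/n}\left(\frac{uW}\phi\right)^{1/n}dV\leq\|ua^{1/n}\|_{L^{n/(n-1)}}\left(\int_D\frac{uW}\phi\,dV\right)^{1/n}.
\]
Together with \eqref{energy2} and \eqref{gain}, this shows that
\[
I(qm)^{1/(qm)}\leq(Pm)^{1/m}I(m)^{1/m},
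\]
where $P$ is independent of $m\geq m_0$. Iterate along $m_j=q^jm_0$. Since $\sum_jm_j^{-1}=(n+1)/m_0$ and $\sum_jm_j^{-1}\log m_j$ converges, and $m_0$ does not depend on $\gamma$, we arrive at
\[
\max_De^Z=\lim_{j\to\infty}I(m_j)^{1/m_j}\leq CP^{(n+1)/m_0}I(m_0)^{1/m_0}\leq\gamma^{-C}.\qedhere
\]
\end{proof}

\section{The Deformation Theorem}\label{sec4}

In this section Theorem \ref{deform} is proved. Fix $\varepsilon\in(0,1)$, and for each small $\gamma$ choose a solution $(f_\gamma,\lambda_\gamma)$ given by Theorem \ref{existence}. The only term of \eqref{Rhat} not yet under control is the one containing $\gamma f_\gamma$. We first show that it tends to zero unless there is a horizon, and then correct for the conformal factor.

\subsection{Proof of Theorem \ref{deform}: the capillarity term}
For $\delta>0$, call a nonempty compact set $\mathcal T\subset D$ \textit{$\delta$-trapped} if it has the following property. Suppose that $\psi$ is smooth near $x_0\in\mathcal T$, with $\psi(x_0)=0$, $\nabla\psi(x_0)\neq0$, and $\psi\geq0$ on $\mathcal T$ near $x_0$. Then the hypersurface $\{\psi=0\}$, with normal $-\nabla\psi/|\nabla\psi|$, satisfies $\theta_+(x_0)\leq-(n-1)\delta$.

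\begin{lemma}\label{trapped}
Suppose that $\gamma\max|f_\gamma|$ does not tend to $0$ as $\gamma\to0$. Then, after possibly replacing $k$ by $-k$, there is a $\delta$-trapped set in $\mathring M^n$ for some $\delta>0$.
\end{lemma}

\begin{proof}
The functions $f_\gamma$ are odd, and the system is invariant under $(f,k)\mapsto(-f,-k)$. We may therefore assume that there are $\gamma_j\to0$ for which $v_j=\gamma_jf_{\gamma_j}$ satisfies $\max_{M'}v_j\to\delta>0$. Let $\mathcal T$ consist of all points $x$ such that, along some subsequence, there are $y_j\in M'$ with $y_j\to x$ and $v_j(y_j)\to\delta$. This set is nonempty and compact.

Let $x_0$ and $\psi$ be as in the definition, and pass to a subsequence with points $y_j\to x_0$ as above. After adding $d(x_0,\cdot)^4$ to $\psi$, we may assume that $\psi>0$ on $\mathcal T\setminus\{x_0\}$ within a small closed ball $\mathcal B$ about $x_0$. Choose $\eta_j\searrow0$ so slowly that
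\[
\gamma_j=o(\eta_j),\qquad\max_{M'}v_j-v_j(y_j)=o(\eta_j),
\]
and let $x_j$ maximize $v_j-\eta_j\psi$ on $\mathcal B\cap M'$. Comparison with $y_j$ shows that $v_j(x_j)\to\delta$ and $\limsup\psi(x_j)\leq0$. Hence every limit point of $x_j$ lies in $\mathcal T\cap\{\psi\leq0\}$, which means that $x_j\to x_0$. Moreover $x_j\notin\partial M'$ for large $j$, since $v_j$ vanishes on $\partial M'$.

Thus at $x_j$ we have $\nabla v_j=\eta_j\nabla\psi$ and $\nabla^2v_j\leq\eta_j\nabla^2\psi$. Consequently $e_1=\nabla\psi/|\nabla\psi|$ and $K\leq|w|\nabla^2\psi/|\nabla\psi|$, and \eqref{I} gives
\[
0\leq\Tr\left[A\left(|w|\frac{\nabla^2\psi}{|\nabla\psi|}-k-v_jg\right)\right].
\]
Because $\phi\geq1$, we also have $W\geq\eta_j|\nabla\psi|/\gamma_j\to\infty$ at $x_j$. So $|w|\to1$, and by \eqref{a} the tensor $A$ converges to the projection onto $\nabla\psi(x_0)^\perp$. In the limit $0\leq-\theta_+(x_0)-(n-1)\delta$, and hence $\mathcal T$ is $\delta$-trapped.

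If $\mathcal T$ met the collar $\{0\leq r\leq3r_0\}$, we could take $x_0\in\mathcal T$ with $r(x_0)$ maximal and $\psi=r(x_0)-r$. This would contradict \eqref{collar}. Therefore $\mathcal T\subset\mathring M^n$.
\end{proof}

To pass from $\mathcal T$ to a horizon we use the existence theorem of Andersson-Metzger \cite{AM} and Eichmair \cite[Section 3]{Eichmair}, in the all-dimensional form given by the latter. Let $X$ be a compact connected domain in an initial data set, whose smooth boundary is the disjoint union of nonempty closed hypersurfaces $\partial_-X$ and $\partial_+X$. Assume that $\theta_+<0$ on $\partial_-X$ for the normal pointing into $X$, and $\theta_+>0$ on $\partial_+X$ for the normal pointing out of $X$. Then there is a relatively open subset of $X$, containing a neighborhood of $\partial_-X$ and avoiding a neighborhood of $\partial_+X$, whose relative boundary is almost minimizing, is smooth outside a closed set of dimension at most $n-8$, and has $\theta_+=0$ for the outer normal.

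\begin{lemma}\label{horizon}
If $\mathring M^n$ contains a $\delta$-trapped set $\mathcal T$, then it contains an apparent horizon.
\end{lemma}

\begin{proof}
Let $C_0=\max_D(|\Ric|+n|\nabla k|)$. Choose $r_1>0$ smaller than $d(\mathcal T,\partial M^n)$ and the injectivity radius of $D$, with $C_0r_1<\delta$. Let $\mathcal N$ be the open $r_1$-neighborhood of $\mathcal T$, and take a smooth open set $U_0$ with $\mathcal T\subset U_0\subset\subset\mathcal N$. Pick a nonnegative $\zeta\in C_0^\infty(\mathcal N)$ so large on $\partial U_0$ that this hypersurface has $\theta_+<0$ with respect to the modified tensor $k-\frac\zeta{n-1}g$. Apply the existence theorem, with this tensor, to each component of $M^n\setminus U_0$ which meets $\partial M^n$. Adjoining $U_0$ and the remaining components to the resulting sets, we get an open set $U$ with $\mathcal T\subset U\subset\subset\mathring M^n$. Its boundary $\Sigma$ is nonempty and almost minimizing, and satisfies $\theta_+=\zeta\geq0$ with respect to the original data. It is enough to show that $\ell=d(\Sigma,\mathcal T)\geq r_1$, for then $\zeta$ vanishes near $\Sigma$.

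Suppose that $\ell<r_1$, and that this distance is realized by a geodesic from $x_0\in\mathcal T$ to $y\in\Sigma$. The ball $B_\ell(x_0)\subset U$ touches $\Sigma$ at $y$. So the tangent cones of $\Sigma$ at $y$ lie in a half-space and are hyperplanes, and $y$ is a regular point. For small $\sigma>0$, bend $\Sigma$ outward near $y$ to obtain a small hypersurface $\Sigma'$, disjoint from $U$ and tangent to $\Sigma$ at $y$, whose second fundamental form at $y$ is smaller by $\sigma g$. For each point $x\neq y$ of the geodesic, $y$ is then a nondegenerate minimum of $d(x,\cdot)$ on $\Sigma'$. Hence $\psi=d(\cdot,\Sigma')-\ell$ is smooth along the geodesic, up to and including $x_0$. It vanishes at $x_0$ and is nonnegative on $\mathcal T$.

Along the geodesic, with unit tangent $\nu$, the mean curvature of the level sets of $\psi$ satisfies $H'\leq-\Ric(\nu,\nu)$ by the Riccati equation. It follows that $\theta_+'\leq C_0$, and so
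\[
-(n-1)\sigma\leq\theta_+^{\Sigma'}(y)\leq-(n-1)\delta+C_0\ell<-(n-2)\delta.
\]
This is a contradiction for small $\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{deform}: the conformal correction}
Assume now that $M^n$ contains no apparent horizon. Replacing $k$ by $-k$ interchanges $\theta_+$ and $\theta_-$, so Lemmas \ref{trapped} and \ref{horizon} show that $\gamma\max|f_\gamma|\to0$. By Proposition \ref{curvature}, for all small $\gamma$ we then have
\begin{equation}\label{almost}
e^{2t}R_{\hat g}\geq2(\mu-|J|)-3\varepsilon\quad\text{on }D.
\end{equation}
From \eqref{bounds} we know that $t\geq0$ and $e^tW\leq e^Z\leq P$. Since $\phi=e^{(n-1)t/\gamma}$ has integral at most $P$, we conclude that
\begin{equation}\label{small}
g\leq\hat g\leq Pg,\qquad\mathrm{Vol}_g\{t>\sqrt\gamma\}\leq Pe^{-(n-1)/\sqrt\gamma}.
\end{equation}
Inequality \eqref{almost} implies that $R_{\hat g}\geq-C$ everywhere. If $\gamma$ is small it also gives $R_{\hat g}\geq2(\mu-|J|)-4\varepsilon$ on $\{t\leq2\sqrt\gamma\}$. Thus there is a smooth function $G$, vanishing on $\{t\leq\sqrt\gamma\}$, with
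\begin{equation}\label{G}
0\leq G\leq C,\qquad R_{\hat g}+G\geq2(\mu-|J|)-4\varepsilon\quad\text{on }D.
\end{equation}
Let $v$ be the solution on $D$ of
\begin{equation}
-\frac{4(n-1)}{n-2}\Delta_{\hat g}v+v=G,
\end{equation}
which is nonnegative by the maximum principle.

We claim that $\max v\to0$ as $\gamma\to0$. For $l\geq0$, test the equation with $v_l=(v-l)_+$. Using $g\leq\hat g\leq Pg$ and the Sobolev inequality of $(D,g)$, with exponent $p=\frac{2n}{n-2}$, we find
\[
\|v_l\|^2_{L^p}\leq P\int_DGv_l\,dV\leq P\|G\|_{L^n}\|v_l\|_{L^p}\mathrm{Vol}_g\{v>l\}^{1/2}.
\]
Hence for $l'>l$,
\[
(l'-l)\mathrm{Vol}_g\{v>l'\}^{1/p}\leq P\|G\|_{L^n}\mathrm{Vol}_g\{v>l\}^{1/2}.
\]
Since $p>2$, the standard De Giorgi-Stampacchia iteration gives $\max v\leq P\|G\|_{L^n}$. By \eqref{small} this is at most $\gamma^{-C}e^{-(n-1)/(n\sqrt\gamma)}$, and the claim follows.

Finally, set $\tilde g=(1+v)^{4/(n-2)}\hat g\geq g$. Its scalar curvature is
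\[
R_{\tilde g}=(1+v)^{-\frac{n+2}{n-2}}\left(R_{\hat g}+G+(R_{\hat g}-1)v\right).
\]
In view of \eqref{G} and $R_{\hat g}\geq-C$, we have $R_{\tilde g}\geq2(\mu-|J|)-5\varepsilon$ for small $\gamma$. As $\varepsilon$ was arbitrary, restricting $\tilde g$ to $M^n$ completes the proof of Theorem \ref{deform}.\qed

\section{Black Hole Existence}\label{sec5}

We now apply the deformation theorem, relate the outcome to earlier criteria, and show that the constant is optimal for cubes.

\subsection{Proof of Theorem \ref{main}}
Suppose that there is no apparent horizon. For $\varepsilon\in(0,\Lambda)$, Theorem \ref{deform} provides a metric $\tilde g\geq g$ with $R_{\tilde g}\geq2(\Lambda-\varepsilon)$ on $\Omega$. Consider a cube, or a nonPSC-band if $n\leq7$, which is immersed in $\Omega$. Its width for the pullback of $g$ is at most its width for the pullback of $\tilde g$. By \eqref{riem}, the latter is at most $\pi\sqrt{2(n-1)/(n(\Lambda-\varepsilon))}$. Letting $\varepsilon\to0$ and taking the supremum over all such immersions contradicts \eqref{new}.

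For Corollary \ref{cor}, truncate each end at a large coordinate sphere. These spheres are untrapped, and Theorem \ref{main} applies with $\Omega$ the given cube and $\Lambda=\min_\Omega(\mu-|J|)$. The optimality assertions of both results are proved in Section \ref{examples}.

\subsection{Comparison to earlier results}\label{comparison}
Condition \eqref{old} implies \eqref{new}, so Theorem \ref{main} contains the existence statement of \cite[Theorem 1.5]{HKKZ}. In dimension 3, it is shown in \cite[Section 6.2]{HKKZ} that $\Rad_t$ is no smaller than the radius $\Rad_{sy}$ used in \cite{SY}. The hypothesis of \cite[Theorem 2]{SY} may therefore be weakened to
\begin{equation}
\Rad_{sy}(\Omega)>\frac{2\pi}{\sqrt{3\Lambda}}.
\end{equation}
The restriction $n\leq7$ for the torical-radius enters only through \eqref{riem}. The same proof applies to any topologically defined class of bands for which that inequality is known. In arbitrary dimension, this includes the $\hat A$-overtorical bands treated by Zeidler \cite{Zeidler} and the SYS bands treated by Jia \cite[Theorem A.4]{Jia}.

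\subsection{Examples}\label{examples}
Fix $n\geq3$ and $\Lambda>0$, and let $\alpha=\sqrt{n\Lambda/(2(n-1))}$, so that the right-hand side of \eqref{new} is $\pi/\alpha$. Let $0<T<\pi/(2\alpha)$ and $L>0$. Choose a smooth function $\varphi_0:\mathbb R\to(0,1]$ with $\varphi_0(z)=\cos^{2/n}(\alpha z)$ for $|z|\leq T$, and $\varphi_0=1$ for large $|z|$. Choose also a smooth nonincreasing $\chi:[0,\infty)\to[0,1]$ with compact support, which equals 1 on $[0,nL]$. On $\mathbb R\times\mathbb R^{n-1}$, with coordinates $(z,x)$, define
\begin{equation}
g=dz^2+\varphi^2|dx|^2,\qquad\varphi=1-\chi(|x|)\left(1-\varphi_0(z)\right),\qquad k=0.
\end{equation}
This data set is Euclidean outside a compact set. In particular, a large ball $M^n$ has untrapped boundary.

Since $\varphi$ is nondecreasing in $\rho=|x|$, each cylinder $\{\rho=\mathrm{const}>0\}$ has mean curvature
\[
H=(n-2)\varphi^{-1}\partial_\rho\log(\rho\varphi)>0.
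\]
An apparent horizon would be a compact minimal hypersurface. At a point where $\rho$ is maximal it would touch one of these cylinders from inside. As in the proof of Lemma \ref{horizon} it would be regular there, and its mean curvature in the direction $\partial_\rho$ would be positive. Hence the data contain no apparent horizon.

On the cube $\Omega=[-T,T]\times[-L,L]^{n-1}$ we have $g=dz^2+\cos^{4/n}(\alpha z)|dx|^2$. The level sets of $z$ are flat and umbilic, with mean curvature $H=-\frac{2(n-1)}n\alpha\tan(\alpha z)$. Therefore
\[
2(\mu-|J|)=R=-2H'-\frac n{n-1}H^2=\frac{4(n-1)}n\alpha^2=2\Lambda.
\]
Moreover $\ell_1=2T$, and $\ell_i\geq2L\varphi_0(T)$ for $i\geq2$. Taking $T$ close to $\pi/(2\alpha)$ and then $L$ large makes the cubical-width arbitrarily close to $\pi/\alpha$. This proves that the constants in Theorem \ref{main} and Corollary \ref{cor} are optimal for cubes. Note that these examples have negative energy density somewhere outside $\Omega$, which is permitted here just as in \cite{HKKZ,SY}.

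\appendix

\section{Existence and Regularity for the Coupled System}\label{app}

In this appendix we complete the proof of Theorem \ref{existence}. The parameter $\gamma\leq\gamma_0$ is fixed, and constants may now depend on it. We replace $k$ by $\varsigma k$, for $\varsigma\in[0,1]$, and regard $(f,Z)$ as the unknowns. This is legitimate because the map
\[
\lambda\mapsto\tfrac12\log\left(1+e^{2\lambda}|\nabla f|^2\right)+\gamma\lambda
\]
has derivative $s+\gamma\geq\gamma$, so that $\lambda$, $A$, and $N$ are smooth functions of $(x,\nabla f,Z)$. The system takes the form
\begin{equation}\label{form}
A^{ij}\nabla_{ij}f=F_1(x,f,\nabla f,Z),\qquad\Div(NA\nabla Z)=F_2(x,f,\nabla f,Z,\nabla Z,\nabla^2f),
\end{equation}
where $F_1$ and $F_2$ are smooth and depend smoothly on $\varsigma$. By Section \ref{sec3}, smooth solutions have $|f|+|\nabla f|+|Z|\leq C$ uniformly in $\varsigma$. On this range both equations are uniformly elliptic. Furthermore, since $\nabla\lambda=(\nabla Z-K(w))/(\gamma+s)$,
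\begin{equation}\label{linear}
|F_2|\leq C\left(1+|\nabla Z|+|\nabla^2f|\right).
\end{equation}
Fix a H\"older exponent $\beta\in(0,1)$.

\begin{proposition}\label{regularity}
The smooth solutions $(f,Z)$ of \eqref{form}, for $\varsigma\in[0,1]$, form a bounded subset of $C^{2,\beta}(D)\times C^{1,\beta}(D)$.
\end{proposition}

\begin{proof}
It suffices to bound $\Theta=\max(|\nabla^2f|+|\nabla Z|)$. Indeed, the coefficients and $F_1$ are then uniformly Lipschitz and $F_2$ is bounded, so that \cite[Theorems 6.2 and 8.32]{GT} apply.

Suppose that $\Theta_j\to\infty$ along a sequence of solutions, with the maximum attained at $x_j$. In normal coordinates at $x_j$ for the metric $\Theta_j^2g$, consider the functions $\Theta_j(f_j-f_j(x_j))$ and $Z_j$. The gradient of the first is uniformly bounded. The rescaled quantity $|\nabla^2f|+|\nabla Z|$ is at most 1, with equality at the origin. Thus the coefficients are uniformly Lipschitz. The rescaled $F_1$ tends to zero in the Lipschitz norm, and by \eqref{linear} the rescaled $F_2$ is $O(\Theta_j^{-1})$. By the same interior estimates, a subsequence converges in $C^2_{loc}\times C^1_{loc}$ to a pair $(f,Z)$ on $\mathbb R^n$. The limit has $\nabla f$ and $Z$ bounded, and satisfies
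\[
A^{ij}(\nabla f,Z)\,\partial_{ij}f=0,\qquad\Div(NA\nabla Z)=0,\qquad|\nabla^2f|(0)+|\nabla Z|(0)=1,
\]
the second equation holding weakly.

The De Giorgi-Nash oscillation estimate \cite[Theorem 8.22]{GT} on large balls shows that $Z$ is constant. Then $f$ solves a uniformly elliptic equation whose coefficients are smooth functions of $\nabla f$ alone. Apply the interior H\"older estimate for the gradient \cite[Theorem 13.6]{GT} to $f(Lx)/L$ on the unit ball, and let $L\to\infty$. This shows that $\nabla f$ is constant, which contradicts the normalization at the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Let $\mathcal X$ be the space of pairs $(f,Z)\in C^{2,\beta}(D)\times C^{1,\beta}(D)$ with $f$ odd and $Z$ even under $\iota$. Write the second equation of \eqref{form} as $A^{ij}\nabla_{ij}Z=F_3$, where $F_3$ is a smooth function of the same arguments as $F_2$. Define $\Phi_\varsigma(f,Z)=(f',Z')$ by solving the linear equations
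\[
A^{ij}\nabla_{ij}f'-f'=F_1-f,\qquad A^{ij}\nabla_{ij}Z'-Z'=F_3-Z,
\]
in which $A$, $F_1$, and $F_3$ are evaluated at $(f,Z)$. These are uniquely solvable, with $(f',Z')\in C^{3,\beta}\times C^{2,\beta}$. Since $\iota^*k=-k$, the tensor $A$ and the function $F_3$ are even while $F_1$ is odd, so $(f',Z')\in\mathcal X$. Hence $\Phi_\varsigma$ is a continuous family of compact, continuously differentiable maps of $\mathcal X$. Its fixed points are smooth solutions of \eqref{form} by bootstrapping, and by Proposition \ref{regularity} they lie inside a fixed ball. The Leray-Schauder degree of $\mathrm{Id}-\Phi_\varsigma$ on this ball is therefore independent of $\varsigma$.

When $\varsigma=0$, the maximum principle applied to \eqref{I} gives $f=0$. Then $Z=\gamma\lambda$, and \eqref{II} reduces to
\[
\gamma\left(\Delta\lambda+|\nabla\lambda|^2\right)=\varepsilon+\gamma\sqrt{1+|\nabla\lambda|^2}-\gamma^{-2}e^{-\lambda}.
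\]
Evaluation at the extrema of $\lambda$ shows that the only solution is the constant $\lambda_0$ with $e^{-\lambda_0}=\gamma^2(\varepsilon+\gamma)$. At this solution, the linearization of the first equation is $e^{\lambda_0}\Delta\dot f=n\gamma\dot f$, which forces $\dot f=0$. The linearization of the second is then $\gamma\Delta\dot Z=(\varepsilon+\gamma)\dot Z$, which forces $\dot Z=0$. Thus $\Phi_0$ has a single fixed point and it is nondegenerate, so the degree is $\pm1$. It follows that $\Phi_1$ has a fixed point. This is the desired solution, and it satisfies \eqref{bounds} by Lemma \ref{floor} and Proposition \ref{ceiling}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} L. Andersson and J. Metzger, \textit{The area of horizons and the trapped region}, Comm. Math. Phys. \textbf{290} (2009), 941--972.

\bibitem{BrayKhuri} H. Bray and M. Khuri, \textit{P.D.E.'s which imply the Penrose conjecture}, Asian J. Math. \textbf{15} (2011), 557--610.

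\bibitem{BW} S. Brendle and Y. Wang, \textit{On the spacetime positive energy theorem in arbitrary dimension}, arXiv:2604.18561.

\bibitem{ChaiSun} X. Chai and Y. Sun, \textit{Band width estimates with lower spectral curvature bounds}, arXiv:2504.10142.

\bibitem{Eichmair} M. Eichmair, \textit{The Plateau problem for marginally outer trapped surfaces}, J. Differential Geom. \textbf{83} (2009), 551--583.

\bibitem{GT} D. Gilbarg and N. Trudinger, \textit{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Gromov1} M. Gromov, \textit{Metric inequalities with scalar curvature}, Geom. Funct. Anal. \textbf{28} (2018), 645--726.

\bibitem{Gromov2} M. Gromov, \textit{Four lectures on scalar curvature}, in Perspectives in Scalar Curvature, Vol. 1, World Scientific, 2023.

\bibitem{HKKZ} S. Hirsch, D. Kazaras, M. Khuri, and Y. Zhang, \textit{Spectral torical band inequalities and generalizations of the Schoen-Yau black hole existence theorem}, Int. Math. Res. Not. (2024), arXiv:2301.08270.

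\bibitem{Jia} R. Jia, \textit{The Schoen-Yau-Schick obstruction in all dimensions}, arXiv:2611.24429.

\bibitem{OA1} OpenAI, \textit{The spacetime Penrose inequality and enclosing area}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OA2} OpenAI, \textit{Boundary graph deformations for the spacetime Penrose inequality}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Rade} D. R\"ade, \textit{Scalar and mean curvature comparison via $\mu$-bubbles}, Calc. Var. Partial Differential Equations \textbf{62} (2023).

\bibitem{SY2} R. Schoen and S.-T. Yau, \textit{Proof of the positive mass theorem II}, Comm. Math. Phys. \textbf{79} (1981), 231--260.

\bibitem{SY} R. Schoen and S.-T. Yau, \textit{The existence of a black hole due to condensation of matter}, Comm. Math. Phys. \textbf{90} (1983), 575--579.

\bibitem{Serre} D. Serre, \textit{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

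\bibitem{WXY} J. Wang, Z. Xie, and G. Yu, \textit{A proof of Gromov's cube inequality on scalar curvature}, J. Differential Geom. \textbf{128} (2024).

\bibitem{Zeidler} R. Zeidler, \textit{Width, largeness and index theory}, SIGMA \textbf{16} (2020), 127.

\end{thebibliography}

\end{document}
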